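\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\QED}{\hfill\rule[-1.5pt]{6pt}{10pt}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{\Large\bf A Cwikel--Lieb--Rozenblum bound for fermions with an arbitrary repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimension $d\ge3$ a potential well $-U$ binds at most $C_d\,q\int U^{d/2}$ fermions with $q$ spin states, whatever the repulsion between them. The interaction may have any strength and range, and may contain hard cores and many--body terms. The integral can even be replaced by the number of negative eigenvalues of $-\Delta-50U$. For electrons in a curved planar waveguide we obtain a bound which grows only logarithmically as the charge tends to zero.
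\end{abstract}


\section{Introduction}

One of the first questions to ask about an atom, a quantum dot or any other trap of finite depth is how many particles it can hold. For independent fermions with $q$ spin states the answer is $q$ times the number of one--particle bound states. If the trap is a potential $-U\le0$ in $\R^d$, $d\ge3$, the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cw,L1,Ro} bounds the latter number by a multiple of the phase--space volume $\int U^{d/2}$.

It is tempting to think that a repulsion between the particles can only help such an estimate. Exner and Vugalter \cite{EV}, who studied the question for curved waveguides, pointed out why this does not follow. Binding is decided by a difference of two ground--state energies, and the repulsion raises both of them. They therefore used one--particle counting for neutral fermions only. For charged ones they found a different condition, whose upper bound grows at least like $e^{-2}$ when the charge $e$ tends to zero.

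The situation in atomic physics is similar. Ruskai \cite{Ru} and Sigal \cite{Si} showed that a nucleus of charge $Z$ binds finitely many electrons, and Lieb \cite{L2} proved that $N<2Z+1$. Improvements were found in \cite{LSST,Na}, see also the review \cite{Na2}, and a proof of $N\le Z+C$ has recently been announced \cite{OA}. In all this work it is the long--range repulsion which expels the surplus particles. We are not aware of any earlier bound that is uniform in the interaction, nor of a proof that a compactly supported well binds only finitely many fermions with a general short--range repulsion.

The aim of this paper is to show that for $d\ge3$ the Pauli principle alone is enough: the CLR bound, with a larger constant, holds for {\em every} repulsive interaction. We describe the setting in the next section. In Section~3 we treat the waveguide of \cite{EV} by a short argument, which replaces $e^{-2}$ by $\log e^{-2}$. It also exposes the real difficulty. Local estimates allow a bounded number of particles on each dyadic length scale, and without a long--range force there are infinitely many scales to sum over.

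The main result is stated and proved in Section~4. Its key step says that a spherical shell on which the attraction is weak adds only a bounded amount to our bound on the particle number, however large the ratio of its radii. This rests on a Hardy inequality in which all the fermions but one enjoy a much better constant than usual. Consequences and open problems are collected in the last section.


\section{Preliminaries}

A particle has coordinates $z=(x,\sigma)\in\R^d\times\{1,\dots,q\}$, and integrals over $z$ include the spin sum. The units are such that $\hbar=2m=1$. A {\em system} is a pair $(U,W)$, with $W=(W_n)_{n\ge0}$, subject to the following assumptions:
\begin{description}
\item{\em (i)} $d\ge3$ and $0\le U\in L^{d/2}(\R^d)+L^\infty(\R^d)$,
\item{\em (ii)} $W_n(z_1,\dots,z_n)$ is a symmetric measurable function with values in $[0,\infty]$, and $W_0=0$,
\item{\em (iii)} $W_n(z_1,\dots,z_n)\ge W_{n-1}(z_1,\dots,z_{n-1})$.
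\end{description}
A sequence $W$ satisfying {\em (ii)} and {\em (iii)} is called a {\em repulsion}. The basic example is $\sum_jv(z_j)+\sum_{j<l}w(z_j,z_l)$ with any $v\ge0$ and any symmetric $w\ge0$, infinite values being allowed. In particular, the positive part of an external potential can be included in $W$. A sum of repulsions is again a repulsion.

We write $\langle F\rangle_\phi:=\int F|\phi|^2$, even if $\phi$ is not normalized. The energy of an $n$--particle function $\phi\in H^1$ is
\begin{equation}\label{form}
Q[\phi]=\sum_{j=1}^nh_j[\phi]+\langle W_n\rangle_\phi\,,\qquad
h_j[\phi]:=\|\nabla_j\phi\|^2-\langle U(x_j)\rangle_\phi\,.
\end{equation}
A {\em state} is an antisymmetric $\phi\in H^1$ with $\langle W_n\rangle_\phi<\infty$. Let $E_n$ be the infimum of $Q$ over normalized $n$--particle states, so that $E_0=0$. By {\em (i)}, $U$ is infinitesimally form bounded, and hence $E_n>-\infty$. We say that the system {\em binds $N$ particles} if there is a normalized $N$--particle state $\psi$ with
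\begin{equation}\label{binding}
Q[\psi]\le\min_{n<N}E_n\,.
\end{equation}
For the usual decaying one-- and two--body potentials, the HVZ theorem identifies the right--hand side with $E_{N-1}$ and with the bottom of the essential spectrum of the $N$--particle Hamiltonian. Absence of binding then means that the discrete spectrum is empty and that the threshold is not an eigenvalue.

From now on $N$ is fixed, and only states of at most $N$ particles are considered. We put
$$
E:=\min_{n\le N}E_n\,,\qquad \tilde Q[\phi]:=Q[\phi]-E\|\phi\|^2,
$$
and call a normalized state with $\tilde Q[\psi]=0$ a {\em ground state}.

Adding $\kappa\sum_j|x_j|^2$ to $W_n$, $\kappa>0$, gives another system. It has a ground state, by Rellich's theorem and lower semicontinuity. Any state can be approximated in norm and in energy by compactly supported ones, so the energies of the new system decrease to $E_n$ as $\kappa\to0$. Now if (\ref{binding}) holds, then either $\psi$ is a ground state, or $E_N<\min_{n<N}E_n$ and this inequality persists for small $\kappa$. Thus {\em if a system binds $N$ particles, then after a possible addition to the repulsion it has an $N$--particle ground state.}

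Two elementary relations will be used repeatedly. For real Lipschitz functions with $\sum_a\chi_a^2=1$ we have the IMS formula
\begin{equation}\label{IMS}
\tilde Q[\phi]=\sum_a\tilde Q[\chi_a\phi]-\Big\langle\sum_a|\nabla\chi_a|^2\Big\rangle_\phi\,.
\end{equation}
Next, let $\phi$ have finite energy and be antisymmetric in the variables whose labels lie outside a set $J$. Then {\em (ii)} and {\em (iii)} give
\begin{equation}\label{removal}
\tilde Q[\phi]\ge\sum_{j\in J}h_j[\phi]+\int\tilde Q[\phi(z_J,\cdot)]\,dz_J\,.
\end{equation}
Almost every slice $\phi(z_J,\cdot)$ is a state, so the last integrand is nonnegative.

We also use the Pauli principle in its standard form \cite{LS}: the one--particle density matrix of a normalized state lies between $0$ and $1$. Finally, for $V\ge0$ let $\NN(V)$ be the maximal dimension of a subspace of $H^1(\R^d)$ whose nonzero elements satisfy $\|\nabla f\|^2<\int V|f|^2$. When finite, this is the number of negative eigenvalues of $-\Delta-V$. The CLR inequality reads
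\begin{equation}\label{CLR}
\NN(V)\le L_d\int_{\R^d}V^{d/2}\,dx\,,\qquad d\ge3\,.
\end{equation}


\section{Charged fermions in a waveguide}

Let $\Sigma\subset\R^2$ be a strip of halfwidth $a$ without self--intersections, built over an infinite curve with curvature $\gamma(s)$. Suppose that $\gamma(s)=0$ for $|s|>b$, and that $\gamma_0:=\|\gamma\|_\infty$ satisfies $0<a\gamma_0\le\theta<1$. Constants in this section depend on $\theta$ only. The definitions and relations of Section~2, except (\ref{CLR}), carry over with the one--particle operator $h=-\Delta_D^\Sigma-(\pi/2a)^2$. We take for $W$ the Coulomb interaction $e^2\sum_{j<l}|x_j-x_l|^{-1}$, $e\ne0$, plus any further repulsion.

Suppose that $N\ge2$ particles are bound, so that we may assume there is an $N$--particle ground state $\psi$. We follow the multiplier method of \cite{L2}, with a quadratic weight as in \cite{Na}. In the natural coordinates $(s,u)\in\R\times(-a,a)$ put
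$$
\ell(s):=\gamma_0^{-1}+(|s|-b)_+\,,\qquad \eta:=\min\{\ell,L\}\,,
$$
and let $\ell_j,\eta_j$ be the values at the $j$--th particle. We have $|\nabla\eta|^2\le C_0:=(1-\theta)^{-2}$. Testing the eigenvalue equation with $\eta_j^2\psi$ gives $\tilde Q[\eta_j\psi]=\|\psi\nabla\eta_j\|^2\le C_0$. We remove the $j$--th particle as in (\ref{removal}), but keep its Coulomb energy, and sum over $j$:
\begin{equation}\label{multiplier}
\sum_jh_j[\eta_j\psi]+e^2\Big\langle\sum_{j<l}\frac{\eta_j^2+\eta_l^2}{|x_j-x_l|}\Big\rangle_\psi\le C_0N\,.
\end{equation}
Let $\Lambda:=\max\{b,\,2/\gamma_0,\,6(C_0+1)e^{-2}\}$ and $L\ge\Lambda$. A particle is called {\em far} if $\ell_j\ge\Lambda$, and {\em near} otherwise. If one of the particles $j,l$ is far, then
$$
|x_j-x_l|\le\ell_j+\ell_l+2b\le3(\ell_j+\ell_l)\,,\qquad
\frac{\ell_j^2+\ell_l^2}{|x_j-x_l|}\ge\frac{\ell_j+\ell_l}6\,.
$$
By monotone convergence, the limit as $L\to\infty$ of the second term in (\ref{multiplier}) is therefore at least $C_0+1$ times the mean number of far particles.

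To estimate the first term, let $p:=1+u\gamma$ be the Jacobian and $g:=p^{1/2}f$. Integration by parts in $u$ gives
$$
h[f]=\iint\Big(p^{-1}|\partial_sf|^2-\frac{\gamma^2}{4p^2}|g|^2\Big)ds\,du+\int t[g]\,ds\,,
$$
where $t[g]:=\|\partial_ug\|_u^2-(\pi/2a)^2\|g\|_u^2$ and $\|\cdot\|_u$ is the norm of $L^2(-a,a)$. Let $\perp$ denote the projection off the lowest transverse mode. Then $\|\partial_ug^\perp\|_u^2\le\frac43t[g]$ and
$$
\|\partial_u(f-g)^\perp\|_u^2\le C\gamma^2\big(\|g\|_u^2+a^2\|\partial_ug\|_u^2\big)\le C'\big(\gamma^2\|g\|_u^2+t[g]\big)\,.
$$
Hence for some $c>0$
\begin{equation}\label{strip}
h[f]\ge\iint\Big(c\,|\partial_sf|^2+c\,|\partial_uf^\perp|^2-C\gamma^2|f|^2\Big)ds\,du\,.
\end{equation}

Divide the interval $\{\ell<\Lambda\}$ into $K\le C(1+b\gamma_0+\log(\gamma_0\Lambda))$ intervals $I$ with $|I|\le\ell_I:=\inf_I\ell$. Then $\ell_I\le\eta\le2\ell_I$ on $I$. On $I\times(-a,a)$, with free ends, the form $\iint(|\partial_sf|^2+|\partial_uf^\perp|^2)$ has the eigenvalues $(\pi i/|I|)^2$ and $(\pi i/|I|)^2+(\pi n/2a)^2$, where $i\ge0$ and $n\ge2$. Since $a<\ell_I$, its spectral projection $\Pi_I$ onto $[0,A\ell_I^{-2}]$ has rank bounded in terms of $A$.

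We insert $\eta f$ into (\ref{strip}), note that $|\gamma|\eta\le1$, and fix $A$ large enough. This yields
$$
h[\eta f]\ge(C_0+1)\int_{\ell<\Lambda}|f|^2dx-cA\sum_I\ell_I^{-2}\|\Pi_I\eta f\|^2.
$$
The subtracted term is the form of a nonnegative operator with trace at most $CK$. By the Pauli principle, the first term in (\ref{multiplier}) is thus at least $C_0+1$ times the mean number of near particles, minus $CqK$. Altogether $(C_0+1)N-CqK\le C_0N$, and we have proved:

\begin{proposition}\label{guide}
If the waveguide binds $N$ fermions of charge $e$, then
$$
N\le C_\theta\,q\,\big\{1+b\gamma_0+\log\big(1+\gamma_0e^{-2}\big)\big\}\,.
$$
\end{proposition}

\begin{remarks}
{\rm (a) No derivatives of the curvature are needed.\\
(b) The logarithm counts the dyadic scales between the radius of curvature and the Bohr radius, where the Coulomb force takes over. A logarithm of similar origin, that of an inverse spectral gap, appears in the estimates of Bravyi and Gosset for fermionic impurity models \cite{BG}.}
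\end{remarks}


\section{Main result: an arbitrary repulsion}

We return to $\R^d$. If nothing is assumed about the strength of the repulsion, no length plays the role of the Bohr radius, and a scale--by--scale count diverges. Nevertheless, the following holds.

\begin{theorem}\label{main}
Assume {\rm (i)--(iii)}. If the system binds $N\ge1$ particles, then
\begin{equation}\label{mainbound}
N\le C_d\,q\,\NN(50U)\le C_d'\,q\int_{\R^d}U^{d/2}\,dx\,,
\end{equation}
where $C_d$ and $C_d'$ depend on the dimension only.
\end{theorem}

The second inequality is (\ref{CLR}), and the rest of the section proves the first. We may suppose that $M:=\NN(50U)$ is finite. The letter $C$ now denotes constants which depend only on $d$; in particular, they do not depend on $N$.

We count the particles with one fixed spin value $\sigma_0$. For a function $f$ on $\R^d$ we put $f_j:=f(x_j)$ if $\sigma_j=\sigma_0$, and $f_j:=0$ otherwise. The number of particles with spin $\sigma_0$ in a Borel set $\Omega$ is denoted by $\nu(\Omega)$, and
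$$
T_\eta[\phi]:=\sum_j\|\nabla_j(\eta_j\phi)\|^2.
$$
We write $B(y,r)$ for open balls and $S(y;r,R):=\{x:r<|x-y|<R\}$, $0\le r<R<\infty$, for shells.

\subsection*{Two kinetic energy inequalities}

The first one is a weighted version of the Lieb--Thirring inequality.

\begin{lemma}\label{LT}
Let $\eta\ge0$ be bounded and Lipschitz, and let $Y\ge0$ be bounded, with $Y=0$ a.e.\ on $\{\eta=0\}$. Then every state satisfies
$$
\Big\langle\sum_jY_j\Big\rangle_\phi\le T_\eta[\phi]+C\|\phi\|^2\int_{\eta>0}Y^{1+d/2}\eta^{-d}\,dx\,.
$$
\end{lemma}
{\em Proof:} Put $t[u]:=\|\nabla(\eta u)\|^2-\int Y|u|^2$ and let $\mu>0$. If $t[u]<-\mu\|u\|^2$, then $f=\eta u$ satisfies $\|\nabla f\|^2<\int_{\eta>0}(Y-\mu)_+\eta^{-2}|f|^2$, and in particular $f\ne0$. By (\ref{CLR}), a subspace whose nonzero elements all have this property has dimension at most $L_d\int_{\eta>0}(Y-\mu)_+^{d/2}\eta^{-d}$. Integrating over $\mu$, we get $\sum_it[u_i]\ge-C\int_{\eta>0} Y^{1+d/2}\eta^{-d}$ for every finite $L^2$--orthonormal family in $H^1$. The claim now follows from the Pauli principle. \QED

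The second inequality is decisive. In three dimensions the Hardy constant is $\frac14$, and we need a constant of about $2$. Antisymmetry provides it for all the particles but one. Other Hardy inequalities for many fermions can be found in \cite{HLT,FHLS}.

\begin{lemma}\label{hardy}
Let $\eta\ge0$ be a radial Lipschitz function with compact support in $\R^d\setminus\{0\}$. Suppose that $\eta(x)=|x|^{4/3}$ on a shell $A$ centered at the origin, and put $w(x):=|x|^{2/3}1_A(x)$. Then every state satisfies
\begin{equation}\label{allbutone}
T_\eta[\phi]\ge\frac{20}9\Big\langle\sum_jw_j-\max_jw_j\Big\rangle_\phi\,.
\end{equation}
\end{lemma}
{\em Proof:} We start with a one--dimensional estimate: for $0<\rho<\rho'<\infty$,
\begin{equation}\label{oneD}
\int_\rho^{\rho'}|f'|^2dt\ge\frac{20}9\,\rho^{2/3}\int_\rho^{\rho'}t^{-8/3}|f|^2dt\,,\qquad f\in H^1_0(\rho,\rho')\,.
\end{equation}
To see this, let $G(t):=t(\sin y-y\cos y)$ with $y=\sqrt{20}\,(\rho/t)^{1/3}$. Differentiation gives $-G''=\frac{y^2}{9t^2}G=\frac{20}9\rho^{2/3}t^{-8/3}G$. Moreover, $G>0$ on $[\rho,\infty)$, because $\sqrt{20}=4.472\ldots$ is less than the first positive root $4.493\ldots$ of $\tan y=y$. The difference of the two sides of (\ref{oneD}) equals $\int G^2|(f/G)'|^2\ge0$.

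Now fix all the spins, and the positions of the particles whose spin is not $\sigma_0$. This reduces the claim to a scalar antisymmetric function $\phi$. Let $P_j$ be the average over the direction of $x_j$, and for a set $J$ of labels put
$$
\phi_J:=\prod_{j\in J}P_j\prod_{j\notin J}(1-P_j)\,\phi\,.
$$
The projections commute with each Laplacian $\Delta_i$ and with functions of the radii. Both sides of (\ref{allbutone}) therefore split into sums over $J$, and it suffices to treat a single $\phi_J$.

If $j\notin J$, the spherical means of $\eta_j\phi_J$ in $x_j$ vanish. The radial Hardy inequality and the first nonzero eigenvalue $d-1$ of the sphere give the constant $\frac{(d-2)^2}4+d-1=\frac{d^2}4\ge\frac94$. Since $\eta^2/|x|^2\ge w$, we obtain
\begin{equation}\label{nonradial}
\|\nabla_j(\eta_j\phi_J)\|^2\ge\tfrac{20}9\langle w_j\rangle_{\phi_J}\,.
\end{equation}

Let next $j\in J$. The function $\phi_J$ depends on the $x_i$, $i\in J$, only through their radii, and it is antisymmetric in these. Its trace on $\{|x_i|=|x_j|\}$ thus vanishes for each $i\in J\setminus\{j\}$. Consequently, for almost all values of the other variables,
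$$
f(t):=t^{(d-1)/2}\,(\eta_j\phi_J)\big|_{|x_j|=t}
$$
is a compactly supported $H^1$ function on $(0,\infty)$ which vanishes at each $t=|x_i|$, $i\in J\setminus\{j\}$. Up to the area of the unit sphere, the kinetic energy in $x_j$ equals
$$
\int_0^\infty\Big(|f'|^2+\frac{(d-1)(d-3)}{4t^2}|f|^2\Big)dt\ge\int_0^\infty|f'|^2dt\,.
$$
Let $\rho_j$ be the largest of the radii $|x_i|$, $i\in J$, which are smaller than $|x_j|$, with $\rho_j=0$ if there is none. Applying (\ref{oneD}) between consecutive radii, and beyond the last one, we find
$$
\|\nabla_j(\eta_j\phi_J)\|^2\ge\tfrac{20}9\big\langle\rho_j^{2/3}|x_j|^{-8/3}\eta_j^2\big\rangle_{\phi_J}\ge\tfrac{20}9\big\langle\rho_j^{2/3}1_A(x_j)\big\rangle_{\phi_J}\,.
$$
Among the particles of $J$ lying in $A$, each one except the outermost is the inner neighbor of another. Hence $\sum_{j\in J}\rho_j^{2/3}1_A(x_j)\ge\sum_{j\in J}w_j-\max_jw_j$ almost everywhere. Together with (\ref{nonradial}) this proves the lemma. \QED

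\subsection*{Local particle numbers}

We say that $U$ is {\em weak} on an open set $\Omega$ if $\int U|f|^2\le\frac1{50}\|\nabla f\|^2$ for all $f\in H^1_0(\Omega)$. For a length $s>0$ put $\tau_s:=(3200\,s^2)^{-1}$. If $\Omega$ lies in a ball of radius $4s$, Hardy's inequality gives $\|f\|^2\le64s^2\|\nabla f\|^2$ on $H_0^1(\Omega)$. If, in addition, $U$ is weak on $\Omega$, then for any system $(U+\tau_s,W)$ and any Lipschitz $\eta$ vanishing outside $\Omega$ we have
\begin{equation}\label{coercive}
\sum_jh_j[\eta_j\phi]\ge\tfrac{24}{25}\,T_\eta[\phi]\,.
\end{equation}
Here and below, $h_j$, $E$ and $\tilde Q$ refer to the system under consideration.

The quantity to be propagated from small to large scales is
\begin{equation}\label{c}
c(\Omega,s):=\sup\,\langle\nu(\Omega)\rangle_\psi\in[0,N]\,,
\end{equation}
where the supremum runs over {\em all} repulsions $W$ and all ground states $\psi$ of $(U+\tau_s,W)$. It is monotone and subadditive in $\Omega$. For $\tau\ge0$, the form $Q$ is unchanged if we add $\tau$ to $U$ and $\tau n$ to $W_n$. Hence $c(\Omega,s)$ is nonincreasing in $s$, and it also bounds $\langle\nu(\Omega)\rangle_\psi$ for the ground states of the original system $(U,W)$.

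Because all repulsions are admitted in (\ref{c}), this bound on ground states implies an inequality for arbitrary states.

\begin{lemma}\label{penalty}
Let $R\ge2r$. Every state $\phi$ of a system $(U+\tau_R,W)$ satisfies
$$
\tilde Q[\phi]\ge\tfrac12\tau_r\,\big\langle\nu(\Omega)-c(\Omega,r)\big\rangle_\phi\,.
$$
\end{lemma}
{\em Proof:} The form $Q_\kappa[\phi]:=Q[\phi]+\langle\kappa\sum_j|x_j|^2-\frac12\tau_r\nu(\Omega)\rangle_\phi$ corresponds to the potential $U+\tau_r$ and the interaction
$$
W_n+(\tau_r-\tau_R)n-\tfrac12\tau_r\nu(\Omega)+\kappa\sum_j|x_j|^2.
$$
This is a repulsion, since $\tau_r-\tau_R\ge\frac34\tau_r$. For $\kappa>0$ the system has a ground state $\psi$. For normalized $\phi$ of compact support we get $Q_\kappa[\phi]\ge Q_\kappa[\psi]\ge E-\frac12\tau_rc(\Omega,r)$. It remains to let $\kappa\to0$ and to remove the support condition by approximation. \QED

Next we show that a region of weak attraction can be emptied at a small cost. We use the geometric localization in Fock space, see e.g.\ \cite{Le}. Let $U$ be weak on an open set $\Omega$ contained in a ball of radius $4s$. Put
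$$
\beta(x):=\min\{1,\,s^{-1}\dist(x,\R^d\setminus\Omega)\}\,,\qquad\vartheta:=\tfrac\pi2\beta^d,\qquad\Omega':=\{\beta=1\}\,,
$$
and for each set $J$ of labels let $\chi_J:=\prod_{j\in J}\sin\vartheta_j\prod_{j\notin J}\cos\vartheta_j$.

\begin{lemma}\label{empty}
Every ground state $\psi$ of a system $(U+\tau_s,W)$ satisfies
\begin{equation}\label{cost}
\langle\nu(\Omega')\rangle_\psi+s^2\sum_J\int\tilde Q[(\chi_J\psi)(z_J,\cdot)]\,dz_J\le C\,.
\end{equation}
In particular, $c(B(y,s),s)\le C$ if $U$ is weak on $B(y,2s)$.
\end{lemma}
{\em Proof:} Let $\eta:=\sin\vartheta$. We have $\sum_J\chi_J^2=1$ and $\sum_J|\nabla\chi_J|^2=\sum_j|\nabla\vartheta|_j^2$, and also $\sum_J\sum_{j\in J}h_j[\chi_J\psi]=\sum_jh_j[\eta_j\psi]$. Since $\tilde Q[\psi]=0$, the relations (\ref{IMS}), (\ref{removal}) and (\ref{coercive}) give
$$
\sum_J\int\tilde Q[(\chi_J\psi)(z_J,\cdot)]\,dz_J\le\Big\langle\sum_j|\nabla\vartheta|^2_j\Big\rangle_\psi-\tfrac12T_\eta[\psi]\,.
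$$
We apply Lemma~\ref{LT} with $Y:=2(|\nabla\vartheta|^2+s^{-2}\eta^2)$. From $Y\le Cs^{-2}\beta^{2d-2}$ and $\eta\ge\beta^d$ it follows that $Y^{1+d/2}\eta^{-d}\le Cs^{-d-2}\beta^{d-2}$. The right--hand side above is therefore at most $s^{-2}(C-\langle\sum_j\eta_j^2\rangle_\psi)$. Since $\eta=1$ on $\Omega'$, this proves (\ref{cost}). \QED

\subsection*{Shells of arbitrary width}

The following lemma is the core of the proof. Two features matter: the constant does not depend on $R/r$, and the inner quantity enters with coefficient one.

\begin{lemma}\label{shell}
If $R\ge2r>0$ and $U$ is weak on $S(y;r/2,4R)$, then
$$
c(B(y,R),R)\le c(B(y,r),r)+C\,.
$$
\end{lemma}
{\em Proof:} By translation and scaling we may take $y=0$ and $r=1$. We write $B_t:=B(0,t)$, $c_1:=c(B_1,1)$ and $\lambda:=\frac12\tau_1=\frac1{6400}$, and we fix a system $(U+\tau_R,W)$. Let $\DD_m$ be the set of states which vanish unless $\nu(B_{2R})=\nu(B_{3R})=m$. We claim that
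\begin{equation}\label{claim}
\tilde Q[\phi]\ge e_m\|\phi\|^2\quad\mbox{for }\phi\in\DD_m\,,\qquad e_m:=\lambda R^{-2}(m-m_0)\,,
\end{equation}
with a number $m_0=c_1+C$ to be chosen. This is trivial for $m\le m_0$. We proceed by induction, assuming that $m>m_0$ and that (\ref{claim}) holds for $m-1$.

Define
$$
\eta(x):=\begin{cases}(2|x|-1)_+^d&\mbox{for }|x|\le1\,,\\ |x|^{4/3}&\mbox{for }1\le|x|\le2R\,,\end{cases}
$$
let $\eta$ decrease linearly to zero for $2R\le|x|\le3R$, and put $\eta=0$ beyond. Let $w$ be as in Lemma~\ref{hardy} with $A=S(0;1,2R)$. For $\phi\in\DD_m$ we set
$$
F:=1+\sum_j\eta_j^2\,,\qquad\xi:=F^{-1/2}\phi\in\DD_m\,.
$$
The functions $F^{-1/2}$ and $\eta_jF^{-1/2}$ form a quadratic partition of unity which, roughly speaking, selects the outermost particle in $B_{2R}$. For this partition (\ref{IMS}) reads
\begin{equation}\label{split}
\tilde Q[\phi]=\tilde Q[\xi]+\sum_j\tilde Q[\eta_j\xi]-\langle\Lambda\rangle_\xi\,,
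\end{equation}
where
$$
\Lambda=\sum_j|\nabla\eta|_j^2-|\nabla\sqrt F|^2=\sum_j|\nabla\eta|_j^2\,\big(1-\eta_j^2/F\big)\,.
$$
The first term in (\ref{split}) is estimated by Lemma~\ref{penalty} with $\Omega=B_1$. For fixed $z_j$ the function $\eta_j\xi$ belongs to $\DD_{m-1}$, so to the second term we can apply (\ref{removal}), the induction hypothesis and (\ref{coercive}). Since $\|\phi\|^2=\langle F\rangle_\xi$, the result is
\begin{equation}\label{step}
\tilde Q[\phi]-e_m\|\phi\|^2\ge\tfrac{24}{25}T_\eta[\xi]+\Big\langle\lambda(\nu(B_1)-c_1)-e_m-\lambda R^{-2}\sum_j\eta_j^2-\Lambda\Big\rangle_\xi.
\end{equation}

Let us estimate the error terms where $\xi\ne0$. Only particles in $B_1$ and in $A$ contribute. On $A$ we have $\eta^2=w^4$ and $|\nabla\eta|^2=\frac{16}9w$. Put
$$
w_*:=\max_jw_j\,,\qquad D:=\sum_jw_j-w_*\,,\qquad F_0:=1+\sum_{j:\,|x_j|<1}\eta_j^2\,,
$$
so that $F=F_0+\sum_jw_j^4$. The contribution of $A$ to $\Lambda$ is $\frac{16}9$ times
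$$
\sum_jw_j-\frac1F\sum_jw_j^5=D+\frac{w_*F_0}F+\frac1F\sum_jw_j^4(w_*-w_j)\le\Big(1+\frac{27}{256}\Big)D+F_0\,.
$$
The inequality is trivial if $w_*=0$. Otherwise $F\ge w_*^4\ge w_*$, and we use $t^3(1-t)\le\frac{27}{256}$ with $t=w_j/w_*$, noting that the term with $w_j=w_*$ vanishes.

Now $\frac{16}9\cdot\frac{283}{256}=\frac{283}{144}<2$, and $\eta^2\le4R^2w$ on $A$. Therefore
\begin{equation}\label{errors}
\Lambda+\lambda R^{-2}\sum_j\eta_j^2\le2D+4\lambda\sum_jw_j+\sum_jY_j+2\,,
\end{equation}
where $Y:=(3\eta^2+|\nabla\eta|^2)1_{B_1}$. To absorb these terms we divide the kinetic energy according to $\frac{24}{25}=\frac9{10}+\frac1{25}+\frac1{50}$:
\begin{align*}
\tfrac9{10}T_\eta[\xi]&\ge2\langle D\rangle_\xi\,,\\
\tfrac1{25}T_\eta[\xi]&\ge\tfrac1{100}\big\langle\textstyle\sum_jw_j\big\rangle_\xi\,,\\
\tfrac1{50}T_\eta[\xi]&\ge\big\langle\textstyle\sum_jY_j\big\rangle_\xi-C_1\|\xi\|^2.
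\end{align*}
The first line is Lemma~\ref{hardy} and the second is the ordinary Hardy inequality. The third is Lemma~\ref{LT} for $50Y$. The integral occurring there is finite for the same reason as in Lemma~\ref{empty}, and $C_1$ depends only on $d$.

Finally, we have $\frac1{100}-4\lambda\ge\lambda$, $\sum_jw_j\ge m-\nu(B_1)$ and $e_m\le\lambda(m-m_0)$. Thus (\ref{step}) and (\ref{errors}) yield
$$
\tilde Q[\phi]-e_m\|\phi\|^2\ge\big(\lambda(m_0-c_1)-C_1-2\big)\|\xi\|^2,
$$
and (\ref{claim}) follows with $m_0:=c_1+(C_1+2)/\lambda$.

Let now $\psi$ be a ground state. We use Lemma~\ref{empty} with $s=R$ and $\Omega=S(0;R,4R)$, for which $\Omega'=\{2R\le|x|\le3R\}$. A slice $\phi=(\chi_J\psi)(z_J,\cdot)$ vanishes whenever one of its particles with spin $\sigma_0$ lies in $\Omega'$. It is therefore a sum of states $\phi_m\in\DD_m$ whose supports are at positive distances from each other, and their energies add. By (\ref{claim}),
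$$
\tilde Q[\phi]\ge\lambda R^{-2}\langle\nu(B_R)-m_0\rangle_\phi\,.
$$
Where $\chi_J\ne0$, no particle of $J$ lies in $B_R$. Hence integration over $z_J$ and summation over $J$ turn the right--hand side into $\lambda R^{-2}\langle\nu(B_R)-m_0\rangle_\psi$. By (\ref{cost}) this is at most $CR^{-2}$, that is, $\langle\nu(B_R)\rangle_\psi\le m_0+C/\lambda$. Taking the supremum over $W$ and $\psi$ completes the proof. \QED

\subsection*{Summation over scales}

It remains to build the space out of $O(M)$ balls and shells on which $U$ is weak. As in the Fefferman--Phong theory \cite{Fe}, the number $M$ enters only as a limit on disjoint families of sets which support a bound state.

\begin{lemma}\label{centers}
There is a set $\ZZ\subset\R^d$ of at most $2M$ points such that $U$ is weak on $S(y;r,R)$ whenever the enlarged shell $S(y;r/3,5R)$ does not meet $\ZZ$.
\end{lemma}
{\em Proof:} Start with $\ZZ=\emptyset$. Call a shell bad if $U$ is not weak on it and its enlargement misses the current set $\ZZ$. By {\em (i)} and the Sobolev inequality, the outer radii of bad shells have a positive lower bound. As long as bad shells exist, choose one, $S(y;r,R)$, whose outer radius is less than twice the infimum of these radii. Add to $\ZZ$ the point $y$ and a point $y^*$ with $|y^*-y|=R$.

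A shell $S(y';r',R')$ chosen later satisfies $R<2R'$. Suppose it meets $B(y,R)$. Then $y$ and $y^*$ lie in $B(y',5R')$. They avoid the enlarged shell, so both are within distance $r'/3$ of $y'$. This gives $R\le2r'/3$ and $B(y,R)\subset B(y',r')$, a contradiction.

The chosen shells are thus disjoint. Each supports a function with $\|\nabla f\|^2<50\int U|f|^2$, so the procedure stops after at most $M$ steps. \QED

\noindent{\em Proof of Theorem \ref{main}:} If $\ZZ$ is empty, then $U$ is weak on every punctured ball. Points have zero capacity, so $U$ is weak on $\R^d$. In that case $Q[\psi]>0=E_0$ for every normalized $N$--particle state, and there is no binding.

Let therefore $\ZZ\ne\emptyset$. Lemma~\ref{centers} with $r=0$ and Lemma~\ref{empty} show that
\begin{equation}\label{ball}
c(B(y,s),s)\le C\qquad\mbox{if}\quad\dist(y,\ZZ\setminus\{y\})\ge10s\,.
\end{equation}

We organize $\ZZ$ into a tree of nets, a construction familiar from computational geometry \cite{HM}. Put $s_k:=2^k$ and $r_k:=12s_k$. Choose $k_0\in\mathbb{Z}$ so that the points of $\ZZ$ are at least $250s_{k_0}$ apart, and set $\ZZ_{k_0}:=\ZZ$. For $k>k_0$ let $\ZZ_k$ be a maximal subset of $\ZZ_{k-1}$ with mutual distances at least $s_k$.

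The vertices of the tree are the pairs $(y,k)$ with $y\in\ZZ_k$. To each $(y',k-1)$ we assign a parent $(y,k)$ with $|y-y'|<s_k$; this forces $y=y'$ if $y'\in\ZZ_k$. The points of $\ZZ=\ZZ_{k_0}$ which descend from $(y,k)$ lie in $B(y,2s_k)$. Let $\Omega_k(y)$ be the set of those $x\in B(y,r_k)$ whose nearest point in $\ZZ$ descends from $(y,k)$, ties being broken by a fixed ordering of $\ZZ$. We put
$$
c_k(y):=c(\Omega_k(y),r_k)\,.
$$

By (\ref{ball}) we have $c_{k_0}(y)\le C$. For $k>k_0$, a point $x\in\Omega_k(y)$ with $\dist(x,\ZZ)<s_k$ belongs to $\Omega_{k-1}(y')$ for some child $(y',k-1)$ of $(y,k)$. The rest of $\Omega_k(y)$ is covered by at most $C$ balls of radius $s_k/10$ to which (\ref{ball}) applies. Subadditivity and monotonicity of (\ref{c}) give
\begin{equation}\label{recursion}
c_k(y)\le\sum_{\rm children}c_{k-1}(y')+C\,.
\end{equation}

Call $(y,k)$ {\em isolated} if all other points of $\ZZ_k$ are at distance at least $250s_k$ from $y$. The points of $\ZZ$ which do not descend from such a vertex are farther than $248s_k$ from $y$, and so $\Omega_k(y)=B(y,r_k)$.

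Suppose that $(y,k)$ is isolated for all $k_1\le k\le k_2$, where $k_1<k_2$. Then each of these vertices with $k>k_1$ has $(y,k-1)$ as its only child, so they all have the same descendants in $\ZZ$. It follows that $S(y;2s_{k_1},240s_{k_2})$ misses $\ZZ$. By Lemma~\ref{centers}, $U$ is weak on $S(y;r_{k_1}/2,4r_{k_2})$, and Lemma~\ref{shell} gives
\begin{equation}\label{run}
c_{k_2}(y)\le c_{k_1}(y)+C\,.
\end{equation}

There are at most $CM$ vertices which are not isolated. Indeed, if $(y,k)$ is one of them, there is another point $y'\in\ZZ_k$ with $|y-y'|<250s_k<s_{k+8}$. One of these two points, say $v$, belongs to $\ZZ_k\setminus\ZZ_{k+8}$. For a given $v\in\ZZ$ this leaves at most eight values of $k$, and for each of them at most $501^d$ choices of $y$.

A maximal run of isolated vertices with the same $y$ begins either at $k_0$ or just after a vertex which is not isolated. The number of such runs is therefore at most $CM$ as well.

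For all large $k$ the set $\ZZ_k$ consists of a single point $y_0$. We descend from $(y_0,k)$ to the level $k_0$, using (\ref{run}) to cross each run in one step and (\ref{recursion}) otherwise. There are at most $CM$ steps and at most $2M$ leaves, hence
$$
c(B(y_0,r_k),r_k)\le CM
$$
with $C$ independent of $k$.

By Section~2 we may assume that $(U,W)$ has an $N$--particle ground state $\psi$. Letting $k\to\infty$, we obtain $\langle\nu(\R^d)\rangle_\psi\le CM$. Summation over the $q$ values of $\sigma_0$ gives $N\le CqM$. \QED


\section{Conclusions}

Independent fermions attain $N=q\,\NN(U)$. Hence the largest number $N_*(U)$ of particles that can be bound with any repulsion at all satisfies
$$
q\,\NN(U)\le N_*(U)\le C_d\,q\,\NN(50U)\,.
$$
In this sense Theorem~\ref{main} is optimal up to its two constants, which we have not tried to make small. It also turns every upper bound on the number of one--particle eigenvalues into a many--body bound. For instance, the Birman--Schwinger estimate in $\R^3$ gives $N\le Cq\iint U(x)U(y)|x-y|^{-2}dx\,dy$. This is the passage from neutral to interacting particles whose absence was noted in \cite{EV}, here in Euclidean space.

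In particular, a bounded well of compact support holds only finitely many fermionic hard spheres, with a bound independent of their diameter. A screened nucleus in $\R^3$, $U(x)=Z|x|^{-1}\exp(-|x|/\ell)$, binds at most $C(Z\ell)^{3/2}$ electrons, however their mutual repulsion is screened. A chemical potential $-\mu\le0$ can be included too. If an $N$--particle state minimizes $Q+\mu n$ over all particle numbers $n$, then $N\le C_d'\,q\int(U-\mu)_+^{d/2}$, because $\sum_j(\mu-U(x_j))_+$ is a repulsion.

The exponent $\frac43$ in Lemma~\ref{shell} is a compromise. It has to exceed one for the gain on large scales to pay for the errors on small ones. At the same time, the localization error has to stay below the Hardy constant $d^2/4$ of the nonradial functions. This cannot be arranged for $d\le2$. Our argument therefore does not decide whether the first inequality in (\ref{mainbound}) has an analogue in one or two dimensions, and it does not remove the logarithm from Proposition~\ref{guide}. Nor does it cover magnetic fields, which spoil the angular decomposition in Lemma~\ref{hardy}. Finally, it would be interesting to know whether $N_*(\alpha U)$ obeys a Weyl law as $\alpha\to\infty$, and with which constant.


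\end{document}
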